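\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\def\eps{\varepsilon}
\def\R{\mathbb{R}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{On the Gelfand problem in long and thin convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the minimal solution of the Gelfand problem $-\Delta u=\lambda e^u$ in a convex set. Its superlevel sets were recently shown to be possibly non-convex, but in the plane they are always connected. We prove that connectedness fails in every dimension $n\geq 8$. In fact, in suitable smooth and uniformly convex sets, the maximum of the solution over parallel hyperplanes follows any prescribed continuous function, up to a rescaling and an arbitrarily small error. In particular, one superlevel set can have arbitrarily many components. The same holds for $(1+u)^p$ with $p>1$, and for every smooth superlinear nonlinearity with $f,f',f''>0$.
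\end{abstract}

\maketitle

\section*{Introduction}

The Gelfand problem asks for a positive solution of
\begin{equation}\label{gelfand}
-\Delta u=\lambda f(u)\quad\text{in }\Omega\,,\qquad u=0\quad\text{on }\partial\Omega\,,
\end{equation}
where $\Omega\subseteq\R^n$ is open and bounded, $\lambda>0$, and the model nonlinearities are $e^u$ and $(1+u)^p$ with $p>1$. In the whole paper $f$ is a fixed smooth function on $[0,\infty)$ with
\begin{equation}\label{hyp}
f>0\,,\qquad f'>0\,,\qquad f''>0\,,\qquad \lim_{t\to\infty} f(t)/t=\infty\,.
\end{equation}
For $\lambda$ below a critical value there is a smallest solution, the \emph{minimal solution}, which is also the only stable one. For $f(u)=e^u$ it describes the steady temperature in a vessel filled with a reacting material. We refer to~\cite{CR,Dup} for the general theory.

We are concerned with the following question: if $\Omega$ is convex, are the superlevel sets of the minimal solution connected, and is there a single hottest point? The answer is positive for sets with $n$ orthogonal hyperplanes of symmetry~\cite{GNN}. It is also positive for uniformly convex sets which are planar or of revolution, by a theorem of Cabr\'e and Chanillo~\cite{CC} (see also~\cite{DGM}). For general convex sets the uniqueness of the critical point has been expected~\cite{DG}, and it is recorded as an open problem in~\cite{EGG,LPZ}.

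Two negative results come closest to the question. De Regibus and Grossi~\cite{DG} obtain minimal solutions with many maxima, in sets which are starshaped but not convex. Zhang~\cite{Zhang}, answering a question of Brezis, obtains minimal solutions with a non-convex superlevel set in uniformly convex sets; these sets are planar, so the superlevel sets are still topological disks. An earlier example of non-convexity, for a specially constructed nonlinearity, is due to Hamel, Nadirashvili and Sire~\cite{HNS}. We show that the answer to the question is negative for \emph{every} $f$ satisfying~\eqref{hyp} and every $n\geq 8$, and that the profile of the solution along a line can be prescribed almost at will (Theorem~\ref{main} and Corollary~\ref{components}). We do not decide the dimensions $3\leq n\leq 7$.

Our use of long tubes is suggested by the work of Pratelli and Saracco~\cite{PS} on the generalized Cheeger problem, where the perimeter is compared with a power of the volume. In a long and thin rectangle their optimal set depends only on the width and is free to slide, so that convexity no longer gives uniqueness. In the same way, in a long tube the minimal solution depends only on the cross-section, and in a straight tube its maximum has no preferred position. We want to break this degeneracy in an arbitrary way while keeping the tube convex. To do so, we cut away a corner and compare two powers of the size $\rho$ of the cut. Our cross-section is a thin plate in $\R^7$ with a conical corner, for which $\lambda$ is exactly critical. The cut lowers the maximum of the solution by an amount of order $\rho^3$. A loss of volume, instead, acts through its \emph{square root}, because of criticality. The cut removes a volume of order $\rho^7$ only, so the two effects can be tuned independently, and the concavity of the square root does the rest. A saddle-node bifurcation is also at the basis of~\cite{Zhang}, and thin sets were used by Dancer to study the regularity of the critical solution, see the account in~\cite{YZ}.

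Section~\ref{prelim} collects known facts. In Section~\ref{plates} we find the limit equation for thin plates, in Section~\ref{existence} we construct the critical plate, and in Section~\ref{corner} we compute the effect of the cut. The counterexamples are in Section~\ref{tubes}.

\section{Preliminary properties\label{prelim}}

Let $D$ be a bounded open convex set. By a solution of~\eqref{gelfand} in $D$ we mean a nonnegative solution in $H^1_0(D)\cap C(\overline D)$, extended by $0$ outside $D$. It is \emph{stable} (\emph{strictly stable}) if the first Dirichlet eigenvalue of $-\Delta-\lambda f'(u)$ in $D$ is nonnegative (positive), and \emph{critical} if this eigenvalue is $0$.

\begin{thm}\label{classical}
The following properties hold.
\begin{itemize}
\item[\bf 1.] If there is a bounded nonnegative supersolution, then there is a minimal solution $u_\lambda$, and it lies below every such supersolution.
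\item[\bf 2.] There is $\lambda^*(D)\in(0,\infty)$ such that $u_\lambda$ exists for $\lambda<\lambda^*(D)$ and does not exist for $\lambda>\lambda^*(D)$. For $\lambda<\lambda^*(D)$ it is strictly stable, and $\lambda\mapsto u_\lambda\in C(\overline D)$ is increasing and continuous.
\item[\bf 3.] If $u_\lambda$ stays bounded as $\lambda\nearrow\lambda^*(D)$, then it converges uniformly to the minimal solution for $\lambda^*(D)$, and this solution is critical.
\item[\bf 4.] If $D$ is symmetric about a hyperplane, then every solution is symmetric, and decreases along the normal lines as one moves away from the hyperplane.
\end{itemize}
\end{thm}

For points 1--3 see~\cite{CR,Dup}. They are usually stated for smooth sets, but the proofs only use the maximum principle, the implicit function theorem, and the compactness of $(-\Delta)^{-1}$ on continuous functions, all of which are available in convex sets. Point 4 is proved in~\cite{BN} with no smoothness assumption.

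We write $u_D$ for the minimal solution with $\lambda=1$, when it exists. Since $x\mapsto u_{\ell D}(\ell x)$ is the minimal solution in $D$ with $\lambda=\ell^2$, changing $\lambda$ is the same as dilating the set, and from now on we take $\lambda=1$.

In the interval $(-1,1)$ point 3 applies. Indeed, testing the equation with $\cos(\pi s/2)$ and using the superlinearity of $f$ bounds $\int u_\lambda\cos(\pi s/2)$ as $\lambda\nearrow\lambda^*$, hence $\max u_\lambda$ by concavity. After a dilation, we get an interval $I=(-a,a)$ and two even, concave, positive functions $U,\varphi$ on $I$ such that
\[
-U''=f(U)\,,\qquad -\varphi''=f'(U)\varphi\,,\qquad U(\pm a)=\varphi(\pm a)=0\,.
\]
We normalize $\varphi$, and define $N,\gamma>0$, by asking that
\begin{equation}\label{norm}
N=\int_I\varphi^2=\frac12\int_I f''(U)\varphi^3=\frac{2\gamma}a\int_I f(U)\varphi\,.
\end{equation}

We will also use the estimate of Keller and Osserman~\cite{Kel,Oss}.

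\begin{lem}\label{KO}
Let $c>0$ and $M\geq0$. If $w$ is $C^2$ and $\Delta w+cw^2\leq M$ in a closed unit ball of $\R^6$ with center $Y_0$, then $w(Y_0)\geq -C(1+\sqrt M)$, where $C$ depends only on $c$.
\end{lem}
\begin{proof}
For large $C$, the function $Z=C(1+\sqrt M)(1-|Y-Y_0|^2)^{-2}$ satisfies $\Delta Z\leq cZ^2-M$. At a negative minimum of $w+Z$ we would have $0\leq\Delta(w+Z)\leq c(Z^2-w^2)<0$. Hence $w\geq -Z$.
\end{proof}

\section{Solutions for thin plates\label{plates}}

In this section we consider sets close to the critical slab $\R^6\times I$, and we show that~\eqref{gelfand} reduces to an equation in $\R^6$ which does not depend on $f$. Points of $\R^7$ are written as $(y,s)\in\R^6\times\R$, the parameter $\eps$ runs along a sequence tending to $0$, and $Y=\eps y$.

\begin{defin}[Plates]
The bounded convex sets $K_\eps\subseteq\R^7$ are \emph{plates with profile $V$} if
\[
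K_\eps=\big\{|s|<b_\eps(y)\big\}\,,\qquad b_\eps(y)=a-\gamma\eps^4V_\eps(\eps y)\,,
\]
where the smooth functions $V_\eps$ converge locally uniformly to $V$, and the derivatives of order $1$, $2$ and $3$ of $y\mapsto V_\eps(\eps y)$ are bounded by $C\eps$. In particular $V$ is Lipschitz. For a function $u$ on $K_\eps$, we set $\tilde u(y,\sigma)=u\big(y,\sigma b_\eps(y)/a\big)$ for $\sigma\in\overline I$, wherever $b_\eps(y)>0$.
\end{defin}

\begin{prop}\label{limit}
Let $K_\eps$ be plates with profile $V$, and let $u_\eps$ be solutions in $K_\eps$ with $u_\eps(y,s)\leq U(s)+C\eps^2$. Then, up to a subsequence,
\begin{equation}\label{conv}
\eps^{-2}\big(\tilde u_\eps(Y/\eps,\sigma)-U(\sigma)\big)\to w(Y)\varphi(\sigma)
\end{equation}
locally uniformly in $\R^6\times\overline I$, where $w\in C^2(\R^6)$ solves
\begin{equation}\label{eff}
\Delta w+w^2=V\,.
\end{equation}
Moreover, the following hold.
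\begin{itemize}
\item[(i)] If the $u_\eps$ are stable, then $2\int w\eta^2\leq\int|\nabla\eta|^2$ for every $\eta\in C^1_c(\R^6)$.
\item[(ii)] If $-\Delta\psi_\eps=f'(u_\eps)\psi_\eps$, with $\psi_\eps\in H^1_0(K_\eps)$ and $0\leq\psi_\eps\leq1$, then up to a subsequence $\tilde\psi_\eps(Y/\eps,\sigma)\to\Phi(Y)\varphi(\sigma)$ locally uniformly, and $\Delta\Phi+2w\Phi=0$.
\end{itemize}
\end{prop}
\begin{proof}
Each estimate below holds uniformly for $|y|\leq R/\eps$, for any fixed $R$ and small $\eps$, with constants depending on $R$. In the variables $(y,\sigma)$ the Laplacian becomes $\Delta+\eps^4E_\eps$, where
\[
E_\eps=\frac{2\gamma}a\,V_\eps(\eps y)\,\partial^2_\sigma+\eps E'_\eps
\]
and $E'_\eps$ is a second order operator with coefficients bounded in $C^1$. The function $v=\tilde u_\eps-U$ is bounded and vanishes for $\sigma=\pm a$. Since $U$ is Lipschitz and $s-\sigma=O(\eps^4)$, we also have $v\leq C\eps^2$. Setting $Q=f(U+v)-f(U)-f'(U)v$, the equation reads
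\begin{equation}\label{eqv}
\Delta v+f'(U)v=-Q+\frac{2\gamma}a\,\eps^4V_\eps(\eps y)f(U)-\eps^4E_\eps v+O(\eps^5)\,.
\end{equation}
The $W^{2,p}$ and Schauder estimates up to the flat boundary give
\begin{equation}\label{schauder}
\|v\|_{C^{2,1/2}(B_{1/2}(y)\times I)}\leq C\Big(\sup_{B_1(y)\times I}|v|+\eps^4\Big)\,.
\end{equation}
Let $w_\eps(Y)=(N\eps^2)^{-1}\int_I v(Y/\eps,\sigma)\varphi(\sigma)\,d\sigma$. Multiplying~\eqref{eqv} by $\varphi$, integrating over $I$ and using~\eqref{norm}, we find
\begin{equation}\label{proj}
\Delta w_\eps+\frac1{N\eps^4}\int_IQ\varphi=V_\eps-\frac1N\int_I\varphi\,E_\eps v+O(\eps)\,.
\end{equation}

We first show that $v=O(\eps^2)$. The right side of~\eqref{proj} is bounded by~\eqref{schauder}, and $Q\geq cv^2$ by~\eqref{hyp}. Thus Jensen's inequality gives $\Delta w_\eps+cw_\eps^2\leq C$, and Lemma~\ref{KO} gives $w_\eps\geq-C$. Together with $v\leq C\eps^2$, this yields $\int_I|v|\varphi\leq C\eps^2$. Now, for every $\tau>0$ and every $y$,
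\[
\sup_I|v(y,\cdot)|\leq\tau\sup_I|\partial_\sigma v(y,\cdot)|+C_\tau\int_I|v(y,\cdot)|\varphi\,.
\]
Call $S(r)$ the supremum of $|v|$ over $|y|\leq r$. Choosing $\tau$ small and using~\eqref{schauder}, we get $S(r)\leq\frac12S(r+1)+C\eps^2$ for $r\leq2R/\eps$. Since $v$ is bounded, $\lfloor R/\eps\rfloor$ iterations give $S(R/\eps)\leq C\eps^2$. By~\eqref{schauder}, then, $v/\eps^2$ is bounded in $C^{2,1/2}$.

We next claim that
\begin{equation}\label{onemode}
\eps^{-2}v(y,\sigma)=w_\eps(\eps y)\varphi(\sigma)+o(1)\,.
\end{equation}
Take any points $y_\eps$ with $|y_\eps|\leq R/\eps$. Up to a subsequence, $\eps^{-2}v(y_\eps+\cdot,\cdot)$ converges locally to a bounded solution of $\Delta v_0+f'(U)v_0=0$ in $\R^6\times I$ which vanishes on the boundary. Expand $v_0$ in the Dirichlet eigenfunctions of $-\partial_\sigma^2-f'(U)$. Every coefficient after the first one is a bounded solution in $\R^6$ of $\Delta c=\nu c$ for some $\nu>0$, hence it vanishes. So $v_0(0,\cdot)$ is a multiple of $\varphi$, which proves~\eqref{onemode}.

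By~\eqref{norm} and~\eqref{onemode}, equation~\eqref{proj} becomes $\Delta w_\eps+w_\eps^2=V_\eps+o(1)$. Therefore $w_\eps$ is bounded in $W^{2,p}_{\rm loc}$ for every $p<\infty$, and a subsequence converges locally uniformly to a solution of~\eqref{eff}, which is $C^2$ because $V$ is Lipschitz. This gives~\eqref{conv}.

Notice now that $f'(\tilde u_\eps)=f'(U)+\eps^2f''(U)\,w\varphi+o(\eps^2)$. Testing the stability inequality with $\eta(\eps y)\varphi(\sigma)$, and using $\int_I(\varphi'^2-f'(U)\varphi^2)=0$, we obtain
\[
0\leq N\eps^{-4}\Big(\int|\nabla\eta|^2-2\int w\eta^2+o(1)\Big)\,,
\]
which is (i). In case (ii), $\tilde\psi_\eps$ is bounded in $C^{2,1/2}$. The argument used for~\eqref{onemode} gives $\tilde\psi_\eps=\Phi_\eps(\eps y)\varphi+o(1)$, where $\Phi_\eps(\eps y)=N^{-1}\int_I\tilde\psi_\eps\varphi$. Multiplying the equation of $\tilde\psi_\eps$ by $\varphi$ and integrating over $I$, we get $\Delta\Phi_\eps+2w\Phi_\eps=o(1)$, and we conclude as before.
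\end{proof}

\section{Existence of a critical plate\label{existence}}

We now look for plates with the conical profile $|Y|-\mu$ whose minimal solution is critical. We need an a priori bound, which comes from the classical choice of test functions of~\cite{CR}.

\begin{lem}\label{apriori}
There is a constant $A_0>0$ with the following property. If $\mu\geq0$, and $w$ solves $\Delta w+w^2=|Y|-\mu$ in $\R^6$ and satisfies the inequality in Proposition~\ref{limit}~(i), then $\mu\leq A_0$ and $w(0)\leq A_0$.
\end{lem}
\begin{proof}
Fix $\eta\in C^\infty_c(B_2)$ with $0\leq\eta\leq1$ and $\eta=1$ in $B_1$. Since $|\Delta\eta^4|\leq C\eta^2$,
\[
\int(w^2+\mu-|Y|)\eta^4=-\int w\,\Delta\eta^4\leq\int w^2\eta^4+C\,,
\]
so $\mu$ is bounded. Let $V=|Y|-\mu$, $\zeta=\eta^5$ and $w_+=\max\{w,0\}$. Testing the equation with $w_+^3\zeta^2$ and the stability inequality with $w_+^2\zeta$, we get
\begin{align*}
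\frac34\int|\nabla w_+^2|^2\zeta^2&=\int(w_+^5-Vw_+^3)\zeta^2+\frac14\int w_+^4\Delta\zeta^2\,,\\
2\int w_+^5\zeta^2&\leq\int|\nabla w_+^2|^2\zeta^2-\int w_+^4\,\zeta\Delta\zeta\,.
\end{align*}
Hence $\frac23\int w_+^5\eta^{10}\leq C\int(w_+^3\eta^{10}+w_+^4\eta^8)$, and Young's inequality bounds $w_+$ in $L^5(B_1)$. Now $-\Delta w_+\leq w_+\cdot w_++C$ weakly in $B_1$, and the coefficient $w_+$ is bounded in $L^5$ with $5>6/2$. The local boundedness theorem for subsolutions~\cite[Theorem~4.1]{HL} then bounds $w_+(0)$.
\end{proof}

For $\mu\geq0$ set $\ell=1+\gamma\eps^4\mu/a$ and $r_\eps(y)=\eps\sqrt{\ell^2+|y|^2}$, and consider the bounded convex sets
\[
C_\eps(\mu)=\big\{|s|<a-\gamma\eps^4(r_\eps(y)-\mu)\big\}=\ell\,C_\eps(0)\,.
\]

\begin{thm}\label{critical}
There are a sequence $\eps\to0$ and numbers $\mu_\eps\to\mu_*$ such that the minimal solution $u_\eps^*$ in $K_\eps^*=C_\eps(\mu_\eps)$ exists, is critical, and satisfies $u_\eps^*\leq U+C\eps^2$. It converges in the sense of~\eqref{conv} to a radial function $w_*$ with
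\[
\Delta w_*+w_*^2=|Y|-\mu_*\,,\qquad \lim_{|Y|\to\infty}w_*(Y)=-\infty\,.
\]
Moreover, there is a radial solution $\Phi>0$ of $\Delta\Phi+2w_*\Phi=0$ which decays exponentially together with its gradient.
\end{thm}
\begin{proof}
Fix $A>A_0$. When $u_{C_\eps(\mu)}$ exists, let $\Theta(\mu)=\sup(u_{C_\eps(\mu)}-U)$. Since $C_\eps(0)\subseteq\R^6\times I$, the function $U$ is a supersolution in $C_\eps(0)$, so $\Theta(0)$ is defined and $\Theta(0)\leq0$. Let $\mu_\eps$ be the supremum of those $\mu\in[0,A]$ for which $\Theta(\mu)$ is defined and at most $A\varphi(0)\eps^2$. By points 2 and 3 of Theorem~\ref{classical} the supremum is attained, the corresponding solution $u^*_\eps$ is stable, and at least one of the following holds:
\[
\mu_\eps=A\,,\qquad \Theta(\mu_\eps)=A\varphi(0)\eps^2\,,\qquad u_\eps^*\text{ is critical}\,.
\]
Up to a subsequence $\mu_\eps\to\mu_*$, and the $K_\eps^*$ are plates with profile $|Y|-\mu_*$. Proposition~\ref{limit} provides a limit $w_*$, and Lemma~\ref{apriori} gives $\mu_*\leq A_0$ and $w_*(0)\leq A_0$. By point 4 of Theorem~\ref{classical}, $u_\eps^*$ is radial and decreasing in $y$. So $\Theta(\mu_\eps)$ can be computed at $y=0$, and~\eqref{conv} gives $\Theta(\mu_\eps)\leq(A_0\varphi(0)+o(1))\eps^2$. For small $\eps$ the first two possibilities are then excluded, and $u_\eps^*$ is critical.

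The function $w_*$ is radial and non-increasing. If it were bounded, then $\Delta w_*\to+\infty$ at infinity, which is impossible for a bounded function. Hence $w_*\to-\infty$, and Lemma~\ref{KO} gives $|w_*|\leq C(1+|Y|)$.

Let $\psi_\eps>0$ be the first eigenfunction of $-\Delta-f'(u_\eps^*)$, with maximum $1$. Schwarz symmetrization in $y$ does not increase its Rayleigh quotient, and the first eigenvalue is simple. Thus $\psi_\eps$ is radial and non-increasing in $y$, and its maximum is attained at $y=0$. Proposition~\ref{limit}~(ii) gives a bounded radial solution $\Phi\geq0$ with $\Phi(0)\varphi(0)=1$, and $\Phi>0$ by the strong maximum principle. Outside a ball we have $w_*\leq-1$, so $-\Delta\Phi+2\Phi\leq0$, and by comparison $\Phi\leq Ce^{-|Y|}$. Interior estimates give the decay of $\nabla\Phi$.
\end{proof}

From now on $\eps$ runs along this sequence, and $r_\eps$ is the function corresponding to $\mu=\mu_\eps$.

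\section{Cutting away the corner\label{corner}}

In this section we make the critical plate smaller in two ways: we round its corner at scale $\rho$, and we reduce its thickness by an amount proportional to $\theta$. Fix a smooth, even, convex function $\chi$ with $\chi(r)=|r|$ for $|r|\geq1$, so that $\chi(r)\geq|r|$ everywhere and $\chi(0)>0$. For $\rho,\theta>0$ let
\begin{equation}\label{cut}
K_\eps(\rho,\theta)=\Big\{|s|<a-\gamma\eps^4\Big(\rho\,\chi\big(r_\eps(y)/\rho\big)-\mu_\eps+\theta\Big)\Big\}\,.
\end{equation}
This set is compactly contained in $K_\eps^*$. So its minimal solution exists and lies below $u_\eps^*$, and by symmetry its maximum $m_\eps(\rho,\theta)$ is attained at the origin.

Let $g(Y)=\chi(|Y|)-|Y|\geq0$, which is supported in the unit ball, and let $g_\rho(Y)=\rho g(Y/\rho)$. Let $\Psi$ be the Newtonian potential of $g$ in $\R^6$, so that $-\Delta\Psi=g$, and $\Psi$ is positive, bounded, and vanishes at infinity. We set
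\[
c_1=\Psi(0)>0\,,\qquad c_2=\Phi(0)\bigg(\frac{\int\Phi}{\int\Phi^3}\bigg)^{1/2}>0\,,
\]
and we fix a compact set $P\subseteq(0,\infty)^2$.

\begin{lem}\label{expansion}
Let $(p,q)\in P$, $\rho=\delta p$ and $\theta=\delta^6q$, and let $w\leq w_*$ be a radial solution in $\R^6$ of
\begin{equation}\label{perturbed}
\Delta w+w^2=|Y|-\mu_*+g_\rho+\theta\,.
\end{equation}
Then, as $\delta\to0$, uniformly with respect to $p$, $q$ and $w$,
\[
w_*(0)-w(0)=\delta^3\big(c_1p^3+c_2\sqrt q\,\big)+o(\delta^3)\,.
\]
\end{lem}
\begin{proof}
It is enough to argue along a subsequence of any given sequence $\delta\to0$, so we may assume that $(p,q)\to(p_0,q_0)$. By Lemma~\ref{KO} and $w\leq w_*$, we have $|w|\leq C(1+|Y|)$ uniformly in $\delta$. The difference $D=w_*-w\geq0$ satisfies
\[
\Delta D+2w_*D=D^2-g_\rho-\theta\,.
\]
We multiply by $\Phi$ and integrate, which is allowed by the exponential decay. The left side gives $0$, while $\int g_\rho=\rho^7\int g$. For $d=D/\delta^3$ we then obtain
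\begin{equation}\label{key}
\int d^2\Phi=q\int\Phi+O(\delta)\,.
\end{equation}

Let us separate the local effect of the cut by writing $d=d_0+d_1$, with $d_0(Y)=p^3\Psi(Y/\rho)$. The function $d_0$ is uniformly bounded, tends to $0$ at every $Y\neq0$, and solves $-\Delta d_0=g_\rho/\delta^3$. Therefore
\[
-\Delta d_1=(w_*+w)(d_0+d_1)+\delta^3q\,.
\]
By~\eqref{key}, $d_1$ is bounded in $L^2_{\rm loc}$, hence in $W^{2,r}_{\rm loc}$ for every $r<\infty$. In particular $w\to w_*$ locally uniformly. Up to a subsequence, $d_1$ converges locally uniformly to a nonnegative radial solution of $\Delta e+2w_*e=0$. A regular radial solution is determined by its value at the origin, so the limit is $\beta\Phi$ for some $\beta\geq0$.

Outside a fixed ball we have $g_\rho=0$ and $w\leq w_*\leq-1$, so that $-\Delta d+2d\leq\delta^3q$. Since $d$ grows at most linearly and is uniformly bounded on the ball, the maximum principle shows that it is uniformly bounded in $\R^6$. Dominated convergence in~\eqref{key} now gives $\beta^2\int\Phi^3=q_0\int\Phi$. Hence $d(0)\to p_0^3\Psi(0)+\beta\Phi(0)=c_1p_0^3+c_2\sqrt{q_0}$.
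\end{proof}

\begin{thm}[Maximum of the solution in the cut plates]\label{structure}
One has
\[
\lim_{\delta\to0}\ \limsup_{\eps\to0}\ \sup_{(p,q)\in P}\bigg|\frac{u_\eps^*(0)-m_\eps(\delta p,\delta^6q)}{\varphi(0)\,\eps^2\delta^3}-c_1p^3-c_2\sqrt q\,\bigg|=0\,.
\]
\end{thm}
\begin{proof}
Fix $\delta$, and choose a subsequence of $\eps$ and points $(p_\eps,q_\eps)\to(p,q)\in P$ which realize the upper limit. The sets $K_\eps(\delta p_\eps,\delta^6q_\eps)$ are plates whose profile is the right side of~\eqref{perturbed}. Their minimal solutions are radial in $y$ and lie below $u_\eps^*\leq U+C\eps^2$. By Proposition~\ref{limit}, a subsequence converges to a radial solution $w$ of~\eqref{perturbed}, and comparing the solutions at $s=0$ gives $w\leq w_*$. The quotient in the statement tends to $(w_*(0)-w(0))/\delta^3$, and Lemma~\ref{expansion} concludes the proof.
\end{proof}

\section{Counterexamples given by long tubes\label{tubes}}

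We now stack the plates~\eqref{cut} into a convex set and stretch it. Let $n\geq8$, and write the points of $\R^n$ as $(x,z)\in\R^{n-7}\times\R^7$. We first check that in a long tube only the cross-section matters.

\begin{lem}\label{tube}
Let $K\subseteq\R^7$ be a bounded open convex set for which $u_K$ exists and is stable. For $t\in[-2,2]$, let $K_t\subset\subset K$ be open convex sets which contain the origin and depend continuously on $t$. Assume that
\[
T=\big\{(x,z):\,x\in(-2,2)^{n-7},\ z\in K_{x_1}\big\}
\]
is convex. For $L>1$ choose a smooth, uniformly convex set $T_L$ with $T\subseteq T_L\subseteq T+B_{1/L}$, and let $\Omega_L=\{(Lx,z):(x,z)\in T_L\}$. Then for large $L$ the solution $u_L=u_{\Omega_L}$ exists and is strictly stable, and
\[
\lim_{L\to\infty}\ \max_{\{x_1=Lt\}}u_L=\max u_{K_t}\qquad\text{uniformly for }t\in[-1,1]\,.
\]
\end{lem}
\begin{proof}
Take open convex sets $K''\subset\subset K'\subset\subset K$ such that $K''$ contains the closures of all the $K_t$. The first eigenvalue $\nu$ of $-\Delta-f'(u_K)$ in $K'$ is positive; let $\psi>0$ be its eigenfunction. For large $L$ we have $\Omega_L\subseteq\R^{n-7}\times K''$, so $u_K(z)$ is a supersolution, $u_L$ exists, and $u_L\leq u_K$. Since $f'(u_L)\leq f'(u_K)$, integrating over the sections shows that the first eigenvalue of $-\Delta-f'(u_L)$ is at least $\nu$. In the same way every $u_{K_t}$ is strictly stable, and hence $\lambda^*(K_t)>1$.

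We use the following comparison. Let $Q\subseteq\R^{n-7}$ be the open cube with center $\bar x$ and side $2R$. Let $u_1,u_2$ solve $-\Delta u=f(u)$ in an open set $G\subseteq Q\times K''$ and be continuous on $\overline G$, with $0\leq u_i\leq u_K$. If $u_1\leq u_2$ on $\partial G\cap(Q\times\R^7)$, then
\begin{equation}\label{decay}
u_1(\bar x,z)\leq u_2(\bar x,z)+Ce^{-\sqrt\nu R}\qquad\text{for }(\bar x,z)\in G\,.
\end{equation}
Indeed, where $u_1>u_2$ we have $-\Delta(u_1-u_2)\leq f'(u_K)(u_1-u_2)$, while the positive function
\[
Z=\psi(z)\sum_i\cosh\big(\sqrt\nu\,(x_i-\bar x_i)\big)
\]
solves $-\Delta Z=f'(u_K)Z$. By the maximum principle, $(u_1-u_2)_+/Z$ is bounded by its values over $\partial Q$, which are at most $Ce^{-\sqrt\nu R}$ because $\inf_{K''}\psi>0$.

Let now $t_L\to t$ in $[-1,1]$, and let $\tau>0$ be so small that $(1+\tau)K_t\subseteq K''$. There is $r>0$ with the following property for large $L$. If $\bar x_1=Lt_L$ and $R=rL$, then the sections of $\Omega_L$ over $Q$ are contained in $(1+\tau)K_t$; if moreover $\bar x=(Lt_L,0,\dots,0)$, they contain $(1-\tau)K_t$. We apply~\eqref{decay} to the pair $u_L,\,u_{(1+\tau)K_t}$ in $\Omega_L\cap(Q\times\R^7)$, and to the pair $u_{(1-\tau)K_t},\,u_L$ in $Q\times(1-\tau)K_t$. This gives
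\[
\max u_{(1-\tau)K_t}-o(1)\leq\max_{\{x_1=Lt_L\}}u_L\leq\max u_{(1+\tau)K_t}+o(1)\,.
\]
We conclude by letting $\tau\to0$, thanks to point 2 of Theorem~\ref{classical}.
\end{proof}

\begin{thm}[Profiles of minimal solutions in convex sets]\label{main}
Let $f$ satisfy~\eqref{hyp}, and let $n\geq8$ and $\lambda>0$. For every continuous $h:[-1,1]\to\R$ and every $\eta>0$, there are a smooth, bounded, uniformly convex set $\Omega\subseteq\R^n$ with $\lambda<\lambda^*(\Omega)$, and constants $c,\kappa,L>0$, such that the minimal solution $u$ of~\eqref{gelfand} satisfies
\[
\Big|\frac1\kappa\Big(\max_{\{x_1=Lt\}}u-c\Big)-h(t)\Big|<\eta\qquad\text{for every }t\in[-1,1]\,.
\]
\end{thm}
\begin{proof}
By a dilation we can take $\lambda=1$, and by approximation we can assume that $h$ is a polynomial. For $t\in[-2,2]$ and $\omega>0$ define
\[
p(t)=1+\frac t{40}\,,\qquad q(t)=\frac{c_1^2}{c_2^2}\,\big(2-p(t)^3-\omega h(t)\big)^2\,.
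\]
For $0.95\leq p\leq1.05$ we have $2-p^3>0$, and the second derivative of $(2-p^3)^2$ is $6p(5p^3-4)>0$. We can therefore fix $\omega$ so small that $2-p^3-\omega h>0$ and $q$ is convex on $[-2,2]$. Then
\begin{equation}\label{choice}
c_1p(t)^3+c_2\sqrt{q(t)}=2c_1-c_1\omega h(t)\,.
\end{equation}
Let $K_t=K_\eps\big(\delta p(t),\delta^6q(t)\big)$, and set
\[
c=u_\eps^*(0)-2c_1\varphi(0)\eps^2\delta^3\,,\qquad\kappa=c_1\omega\varphi(0)\eps^2\delta^3\,.
\]
By Theorem~\ref{structure} and~\eqref{choice}, we can fix first $\delta$ and then $\eps$ so small that $c>0$, all the $K_t$ contain the origin, and
\begin{equation}\label{sections}
\Big|\frac1\kappa\big(\max u_{K_t}-c\big)-h(t)\Big|<\frac\eta2\qquad\text{for every }t\in[-2,2]\,.
\end{equation}

The function $(\rho,r)\mapsto\rho\chi(r/\rho)$ is jointly convex for $\rho>0$, and non-decreasing in $r\geq0$. Since $p$ is affine, while $r_\eps$ and $q$ are convex, the function
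\[
(t,y)\mapsto\delta p(t)\,\chi\Big(\frac{r_\eps(y)}{\delta p(t)}\Big)+\delta^6q(t)
\]
is convex. By~\eqref{cut}, the set $T$ of Lemma~\ref{tube} is then convex, and the lemma applies with $K=K_\eps^*$. In view of~\eqref{sections}, it is enough to take $\Omega=\Omega_L$ with $L$ large. This set is smooth and uniformly convex, being a linear image of $T_L$, and $\lambda^*(\Omega)>1$ because $u_L$ is strictly stable.
\end{proof}

\begin{cor}\label{components}
Let $f$ satisfy~\eqref{hyp}, for instance $f(u)=e^u$, and let $n\geq8$, $\lambda>0$ and $k\in\mathbb N$. There is a smooth, bounded, uniformly convex set in $\R^n$ in which the minimal solution is strictly stable and has a superlevel set with at least $k$ connected components. In particular, it has at least $k$ local maximum points.
\end{cor}
\begin{proof}
Apply Theorem~\ref{main} with $h(t)=\cos(k\pi t)$ and $\eta=1/2$. The set $\{u>c\}$ meets each of the at least $k$ hyperplanes $\{x_1=Lt\}$ with $h(t)=1$, and it avoids the hyperplanes with $h(t)=-1$, which separate them. Each component is compactly contained in $\Omega$, so it contains a local maximum point.
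\end{proof}

\begin{rem}
For $f\equiv1$, the square root of $\max u_K$ is concave under Minkowski addition~\cite{Borell}. No inequality of this kind holds in $\R^7$ for a nonlinearity satisfying~\eqref{hyp}. Indeed, take $h(t)=t^2$ and $\eta=1$ in~\eqref{sections}. Since $\frac12(K_{-1}+K_1)\subseteq K_0$ by convexity, we get
\[
\max u_{(K_{-1}+K_1)/2}<\min\big\{\max u_{K_{-1}},\ \max u_{K_1}\big\}\,.
\]
\end{rem}

\begin{rem}
The restriction on the dimension comes from~\eqref{key}. With plates over $\R^j$ in place of $\R^6$, the cut removes a volume of order $\rho^{j+1}$. We need the square root of this volume to be negligible with respect to the local effect $\rho^3$, and this means $j\geq6$. One more dimension is taken by the thickness of the plate, and one by the axis of the tube. For $n=2$ the conclusion of Corollary~\ref{components} is false for $k\geq2$ by~\cite{CC}, and we do not know whether $8$ is the first dimension in which it holds.
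\end{rem}

\end{document}
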